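# A short proof that every finitely generated field is characterized by one sentence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dittmann and Pop proved that every finitely generated field is characterized, among such fields, by one first-order sentence. Their proof uses higher-dimensional cohomological local–global principles, and in characteristic two it assumes resolution of singularities. We replace these tools by the Tsen–Lang theorem and Scharlau's norm principle. The resulting proof is short, treats all characteristics together, and is unconditional. It also gives bi-interpretability with $\mathbb Z$ and the uniform definability of prime divisors.

## 1. Introduction

All formulas are in the language of rings. The *dimension* $\dim K$ of a field is its Kronecker dimension: the transcendence degree over the prime field, plus one in characteristic zero. A *prime divisor* of $K$ is a discrete valuation ring of $K$ whose residue field has dimension $\dim K-1$. It is *geometric* if its residue field has the same characteristic as $K$.

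**Theorem A.** *For every finitely generated field $K$ there is a sentence $\theta_K$ such that a finitely generated field $L$ satisfies $\theta_K$ if and only if $L\cong K$.*

**Theorem B.** *Every infinite finitely generated field is bi-interpretable, with parameters, with $\mathbb Z$.*

**Theorem C.** *For each $d\ge1$ there is a formula $\mathrm{val}_d(x,\bar y)$ with the following property. In every finitely generated field $K$ of dimension $d$, the nonempty sets $\{x: K\models \mathrm{val}_d(x,\bar y)\}$, as $\bar y$ varies, are exactly the geometric prime divisors. There is also such a formula for all prime divisors.*

### Previous results

Rumely [Ru] treated global fields. Pop [P1] introduced Pfister forms into the subject and later settled dimension two [P2]. Poonen [Po] defined algebraic dependence in all finitely generated fields. Scanlon [Sc] reduced Theorems A and B to the definability of valuations, but his definition of the valuations had a gap.

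The best general result is due to Dittmann and Pop [DP]. They prove Theorems A and B and the geometric case of Theorem C, assuming resolution of singularities over $\mathbb F_2$ when the characteristic is two and the dimension exceeds three. I know of no simpler proof in the literature. Besides the theorems of Rumely and Poonen, their proof uses:

- Kato's cohomological Hasse principles in all dimensions, as proved by Jannsen [Ja] and Kerz–Saito [KS];
- Gabber's prime-to-2 alterations, and resolution of singularities;
- a compactness argument in the space of valuations, and Pop's result in dimension two;
- the bi-interpretability of infinite finitely generated domains with $\mathbb Z$ [AKNS].

### What is new

The proof below keeps the theorems of Rumely and Poonen and uses nothing on this list. It also removes the hypothesis in characteristic two, and Theorem C now covers the non-geometric prime divisors.

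When one defines a valuation by quadratic forms, the hard step is to show that a form represents a given value. In [DP] this step is a local–global principle over $K$. We instead let the value range over a global subfield $k$. By Tsen–Lang, our forms become isotropic after a finite constant extension $l/k$. By the norm principle, they then represent every norm from $l$ over $K$ itself. Applying this to the generic member of a finite-dimensional family lets us control $l$ at one place of $k$ (Lemma 2).

We do not obtain a whole valuation ring this way. We obtain enough of one to test congruences at points, and hence to define the evaluation of polynomials.

Some ideas are borrowed. The anisotropy argument of Lemma 1 and the use of completely split places follow [P1] and [Po]. Recognizing a function by its values at points is Scanlon's idea. Small perturbations by constants are used for function fields in one variable over large fields in [BDD] and [Da], there together with a local–global principle.

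## 2. Results used

Apart from standard algebra and number theory, we use the following four results.

**(TL) Tsen–Lang** [La]. Over a field of transcendence degree $n$ over an algebraically closed field, every quadratic form in more than $2^n$ variables is isotropic, that is, has a nontrivial zero.

For a field $K$, an element $f\in K$ and a tuple $t\in(K^\times)^n$, put
$$\nu_f(Y,Z)=Y^2+YZ+fZ^2,\qquad q_{t,f}=\sum_{e\in\{0,1\}^n}t^e\,\nu_f(Y_e,Z_e),$$
where $t^e=t_1^{e_1}\cdots t_n^{e_n}$. If $4f\ne1$, then $q_{t,f}$ is a nondegenerate quadratic Pfister form in $2^{n+1}$ variables, in every characteristic.

**(N) Norm principle.** Suppose $4f\neq1$ and $q_{t,f}$ is isotropic over a finite extension $K'/K$, not necessarily separable. Then $q_{t,f}$ represents over $K$ every element of $N_{K'/K}(K'^\times)$.

Indeed, an isotropic Pfister form is hyperbolic [EKM, 9.10], so every element of $K'^\times$ is a similarity factor over $K'$. Scharlau's norm principle [EKM, 20.14] says that, for a nondegenerate form of even dimension, the norm of a similarity factor is a similarity factor. Finally, $q_{t,f}$ represents $1$.

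A *base* of a finitely generated field $L$ is a relatively algebraically closed global subfield. In characteristic zero the only base is the field of algebraic elements. In characteristic $p$ the bases are the relative algebraic closures of the fields $\mathbb F_p(s)$, with $s\in L$ transcendental.

**(P) Poonen** [Po, Theorems 1.1, 1.3, 1.4]. Having characteristic zero, and algebraic dependence of a fixed number of elements over the prime field, are expressed by formulas valid in all finitely generated fields. Hence the bases form a definable family, given by formulas independent of the field.

(Poonen's published proof relies on the Milnor conjecture, partly through [P1]. We make no other use of that conjecture.)

A *coding* on a field $F$ consists of a definable copy of $(\mathbb N,+,\cdot)$ and a definable Gödel function $\beta:F^m\times\mathbb N\to F$. This means that every finite sequence in $F$ has the form $\beta(y,0),\dots,\beta(y,r)$ for some $y$.

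**(R) Rumely** [Ru]. There are fixed formulas that define a coding on every global field. In positive characteristic they take an arbitrary nonconstant element as a parameter.

As usual, a coding allows quantification over finite sequences and definitions by recursion. We use two consequences, both given by formulas that depend only on the formulas for the coding.

- For fixed $r$, the ring $F[X_1,\dots,X_r]$ is interpreted in $F$ by sequences of coefficients. Its constants, coefficient maps, derivatives and substitutions are definable.
- The value $G(x)$ is a definable function of a polynomial $G\in\mathbb Z[X_1,X_2,\dots]$, coded in $\mathbb N$, and a coded finite sequence $x$ in $F$.

## 3. A large definable set of integral elements

In this section $k$ is a global field and $K/k$ is a finitely generated regular extension of transcendence degree $n$. Fix $t\in(K^\times)^n$ and a finite separable extension $k'/k$.

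Call $(c,u)\in k^2$ *nonsplit* if the ternary form $\nu_c(Y,Z)-uW^2$ is anisotropic over $k'$. Define
$$D=\{y\in K^\times:\ q_{t,\,c+1/y}\text{ represents $u$ over $K$ for some nonsplit }(c,u)\},$$
$$E(t,k')=\{\lambda(y-y'):\ \lambda\in k,\ y,y'\in D\}.$$

**Lemma 1.** *Let $w$ be a valuation of $K$, trivial on $k$, with value group $\Gamma$. Suppose that its residue field embeds in $k'$ over $k$, and that $w(t_1),\dots,w(t_n)$ are linearly independent in $\Gamma/2\Gamma$. Then $E(t,k')\subseteq\mathcal O_w$.*

*Proof.* It suffices to show $D\subseteq\mathcal O_w$. Let $y\in D$, with witness $(c,u)$, and suppose $w(y)<0$. Then $f=c+1/y$ has residue $c$. Since $\nu_c$ is anisotropic over the residue field,
$$w(\nu_f(x,z))=2\min(w(x),w(z))\qquad\text{for }(x,z)\ne(0,0).$$

Write $u=\sum_e t^e\nu_f(x_e,z_e)$. The nonzero terms have values in different classes modulo $2\Gamma$. So the least value is attained once, and it equals $w(u)=0$. It must belong to the term with $e=0$. Thus $x_0,z_0\in\mathcal O_w$, and all other terms have positive value. Taking residues gives $u=\nu_c(\bar x_0,\bar z_0)$, contrary to $(c,u)$ being nonsplit. ∎

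The next lemma replaces the local–global principles.

**Lemma 2.** *For every nonzero finite-dimensional $k$-subspace $V\subseteq K$ there is a nonzero $b\in V$ with $b^{-1}V\subseteq E(t,k')$.*

*Proof.* **Step 1: a generic zero.** Let $v_1,\dots,v_r$ be a basis of $V$ and let $A=(A_1,\dots,A_{2r})$ be indeterminates. Put
$$g_A=\sum_{i=1}^r A_iv_i,\qquad h_A=\sum_{i=1}^r A_{r+i}v_i,\qquad Q_A=h_A\cdot q_{t,\,g_A/h_A}.$$
The form $Q_A$ has coefficients in $K[A]$.

Let $C$ be an algebraic closure of $k(A)$. By regularity $K\otimes_kC$ is a domain, and its fraction field has transcendence degree $n$ over $C$. By (TL), after clearing denominators, $Q_A$ has a nontrivial zero with coordinates in $K\otimes_kC$. Write this zero as
$$\sum_j z_j\otimes\xi_j,$$
where the vectors $z_j\in K^{2^{n+1}}$ are linearly independent over $k$ and $\xi_j\in C^\times$. Rescale it so that $\xi_1=1$.

**Step 2: specialization.** Let $\eta$ generate the separable closure of $k(A)$ in $k(A,\xi)$. Scale $\eta$ so that its monic minimal polynomial $H(A,X)$ lies in $k[A][X]$. There are an integer $\rho$ and a nonzero $\Delta\in k[A]$ such that every $\xi_j^\rho$ lies in
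$$B=k[A,1/\Delta,\eta]\cong k[A,1/\Delta][X]/(H).$$
Here $\rho=1$ in characteristic zero, and $\rho$ is a power of $p$ in characteristic $p$. We take $\Delta$ divisible by the discriminant of $H$.

Let $a\in k^{2r}$ satisfy $\Delta(a)\ne0$, and let $\eta_a$ be a root of $H(a,X)$. Sending $A\mapsto a$ and $\eta\mapsto\eta_a$ defines a homomorphism $B\to k(\eta_a)$. Since $B[\xi]$ is integral over $B$, this extends to a homomorphism $B[\xi]\to l$, where $l$ is a finite purely inseparable extension of $k(\eta_a)$.

The generic zero specializes to a zero of $Q_a$ over the field $K\otimes_kl$. This zero is nontrivial, because $\xi_1=1$ and the $z_j$ are linearly independent. The norm from $K\otimes_kl$ to $K$ restricts to $N_{l/k}$ on $l$. So, if $h_a\ne0$ and $h_a\ne4g_a$, then (N) gives
$$q_{t,\,g_a/h_a}\text{ represents over $K$ every element of }N_{l/k}(l^\times).\tag{1}$$

**Step 3: choice of a place.** Fix $a^0\in k^{2r}$ with $\Delta(a^0)\neq0$. Then $H(a^0,X)$ is separable. Infinitely many places of $k$ split completely in any given finite separable extension. So there is a nonarchimedean place $\mathfrak p$ whose completion $k_{\mathfrak p}$ contains a copy of $k'$ and a simple root of $H(a^0,X)$. By Hensel's lemma, $a^0$ has a $\mathfrak p$-adically open neighbourhood $U\subseteq k^{2r}$ such that, for all $a\in U$, we have $\Delta(a)\ne0$ and $H(a,X)$ has a root $\eta_a\in k_{\mathfrak p}$.

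Choose a $\mathfrak p$-integral $c\in k$ such that $X^2+X+c$ is irreducible modulo $\mathfrak p$. Remove from $U$ the three proper linear subspaces $h_a=0$, $h_a=4g_a$ and $g_a=ch_a$. The set $U$ remains open and nonempty.

Let $a\in U$, and apply Step 2 with $\eta_a\in k_{\mathfrak p}$. The field $k(\eta_a)$ has a place of residue degree one over $\mathfrak p$. So does its purely inseparable extension $l$, because finite fields are perfect. Choose an element of $l$ with valuation $1$ at that place and $0$ at the other places over $\mathfrak p$. Its norm $u\in k$ has $\mathfrak p$-adic valuation $1$.

On nonzero vectors over $k_{\mathfrak p}$, the form $\nu_c$ takes nonzero values of even valuation. Hence $\nu_c-uW^2$ is anisotropic over $k_{\mathfrak p}$, and so over $k'$. Thus $(c,u)$ is nonsplit, and (1) shows that
$$\frac{h_a}{g_a-ch_a}\in D\qquad\text{for all }a\in U.\tag{2}$$

**Step 4: differences.** Identify $k^{2r}$ with $V\times V$ by $a\mapsto(g_a,h_a)$. Fix $(g,h)\in U$ and put $b=g-ch$. Given $v\in V$, choose $\lambda\in k^\times$ so small $\mathfrak p$-adically that $(g+c\lambda v,\ h+\lambda v)\in U$. By (2), both $h/b$ and $(h+\lambda v)/b$ lie in $D$. Therefore $v/b\in E(t,k')$. ∎

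## 4. Evaluation of polynomials is definable

Let $K$ be a finitely generated field of dimension $n+1$. It has a base $k$ such that $K/k$ is separable. This is clear in characteristic zero. In characteristic $p$, take a separating transcendence basis $s,t_1,\dots,t_n$ of $K/\mathbb F_p$ and let $k$ be the base containing $s$. Fix such a $k$. Then $K/k$ is regular of transcendence degree $n$. Assume for now that $n\ge1$.

A *presentation* $(t,\alpha,\mu)$ of $K/k$ consists of:

- a separating transcendence basis $t=(t_1,\dots,t_n)$;
- an element $\alpha$, integral over $k[t]$, with $K=k(t,\alpha)$;
- the polynomial $\mu\in k[T,X]$, where $T=(T_1,\dots,T_n)$, such that $\mu(t,X)$ is the monic minimal polynomial of $\alpha$ over $k(t)$.

By the primitive element theorem, every separating transcendence basis belongs to a presentation. Fix a presentation and put $R=k[t,\alpha]$.

A *point* is a pair $P=(a,\pi)$, where $a\in k^n$, the polynomial $\mu(a,X)$ is separable, and $\pi\in k[X]$ is an irreducible factor of it. For a point $P$ put $k_P=k[X]/(\pi)$ and $\tau=t-a$. Define
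$$I_P=\Big\{\sum_{i=1}^n\tau_iy_i:\ y_i\in E(\tau,k_P)\Big\},$$
$$M_P=\{z\in K:\ z(1+x)\in I_P\text{ for some }x\in I_P\}.$$

**Lemma 3.** *For each point $P$ there is a valuation $w$ of $K$ with $R\subseteq\mathcal O_w$ and*
$$\tau_1R+\dots+\tau_nR\ \subseteq\ M_P\ \subseteq\ \mathfrak m_w.$$

*Proof.* The polynomial $\mu(a,X)$ has a simple root in $k_P$. By Hensel's lemma, $\mu(a+S,X)$ has a root in $k_P[[S_1,\dots,S_n]]$. This gives a $k$-embedding
$$K\hookrightarrow k_P((S_1))\cdots((S_n))$$
that sends $\tau_i$ to $S_i$ and $R$ into $k_P[[S_1,\dots,S_n]]$. Let $w$ be the restriction to $K$ of the usual valuation with value group $\mathbb Z^n$ and residue field $k_P$.

Then $R\subseteq\mathcal O_w$, and the values $w(\tau_i)$ are positive and form a basis of $\mathbb Z^n$. Lemma 1 gives $I_P\subseteq\mathfrak m_w$. Hence $M_P\subseteq\mathfrak m_w$.

For the other inclusion, let $z=\sum_i\tau_iz_i$ with $z_i\in R$. Put $\delta=\deg_X\mu$. The monomials $\tau^e\alpha^j$ with $e\in\mathbb N^n$ and $0\le j<\delta$ form a $k$-basis of $R$. Let $V$ be the span of those with $e_1+\dots+e_n\le N$, where $N$ is so large that $z_i\alpha^j\in V$ for all $i$ and all $j<\delta$.

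Lemma 2 gives a nonzero $b\in V$ with $b^{-1}V\subseteq E(\tau,k_P)$. Write
$$b=b_0-\sum_{i=1}^n\tau_ib_i,\qquad b_0\in\sum_{j<\delta}k\alpha^j,\quad b_1,\dots,b_n\in V.$$
Then $x=\sum_i\tau_ib_i/b$ lies in $I_P$, and $1+x=b_0/b$. Since $z_ib_0\in V$,
$$z(1+x)=\sum_i\tau_i\,\frac{z_ib_0}{b}\in I_P.$$
So $z\in M_P$. ∎

**Lemma 4.** *For $F\in k[T,X]$ and $z\in K$,*
$$z=F(t,\alpha)\iff z-F(a,\alpha)\in M_P\ \text{ for every point }P=(a,\pi).\tag{3}$$

*Proof.* We have $F(t,\alpha)-F(a,\alpha)\in\sum_i\tau_iR$. So Lemma 3 gives the forward implication.

Conversely, assume the right side and put $y=z-F(t,\alpha)$. For every point, $y$ lies in the maximal ideal of the valuation given by Lemma 3. Suppose $y\ne0$, and write $1/y=r/G(t)$ with $r\in R$ and $0\neq G\in k[T]$. Since $k$ is infinite, there is $a\in k^n$ at which neither $G$ nor the discriminant of $\mu$ in $X$ vanishes. Choose a point $(a,\pi)$, and let $w$ be its valuation. Then $G(t)$ has residue $G(a)\ne0$, so $1/y\in\mathcal O_w$. This contradicts $y\in\mathfrak m_w$. ∎

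By (P) and (R), the ring $k[T,X]$ is interpreted in $K$ by formulas depending only on $n$. So it makes sense to ask whether a map $k[T,X]\to K$ is definable.

**Proposition 5.** *For each $n\ge0$ there is a formula $\mathrm{ev}_n$ with the following property. Every finitely generated field $K$ of dimension $n+1$ has a base $k$ and a presentation $(t,\alpha,\mu)$ such that $\mathrm{ev}_n$, with suitable parameters, defines the map*
$$k[T,X]\to K,\qquad F\mapsto F(t,\alpha).$$

*Proof.* If $n=0$, then $K=k$; take $\alpha=0$ and use (R). Let $n\ge1$, and take $k$ as above.

Being a point is a definable condition on $a$ and on codes for $\pi$ and $\mu$. So is the condition that $(c,u)$ be nonsplit with respect to $k_P$. It says that, for all $x,y,z\in k[X]$, if $\pi$ divides $\nu_c(x,y)-uz^2$ then $\pi$ divides $x$, $y$ and $z$. The definitions of $D$, $E$, $I_P$ and $M_P$ are therefore first-order. Thus the relation $z\in M_P$ between $z$ and $P$ is definable, using $t$ and a code for $\mu$ as further parameters.

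If $F\in k[T]$, then $F(a,\alpha)=F(a)$ is computed definably inside $k$. So (3) shows:

> $(*)$ For every separating transcendence basis $t$ of $K/k$, the map $k[T]\to K$, $F\mapsto F(t)$, is definable.

Now choose a presentation with $d\alpha\neq0$ in $\Omega_{K/k}$, replacing $\alpha$ by $\alpha+t_1$ if necessary. Then $d\alpha$ and some $n-1$ of the $dt_i$ form a basis of $\Omega_{K/k}$. So $\alpha$ belongs to a separating transcendence basis. Applying $(*)$ to that basis shows that $G\mapsto G(\alpha)$ is definable on $k[X]$.

Hence $(F,a)\mapsto F(a,\alpha)$ is definable on $k[T,X]\times k^n$. Now (3) defines $F\mapsto F(t,\alpha)$ on all of $k[T,X]$. Every formula used depends only on $n$. ∎

## 5. Proofs of the theorems

Let $L$ be any finitely generated field. An *$n$-chart* of $L$ is a tuple of parameters such that:

1. it selects a base $k$ of $L$ and a coding on $k$, as in (P) and (R);
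2. with these parameters, $\mathrm{ev}_n$ defines a $k$-algebra homomorphism $\varepsilon:k[T,X]\to L$;
3. every element of $L$ is a quotient of two values of $\varepsilon$.

These conditions are expressed by one formula, valid in all finitely generated fields. By Proposition 5, every such field of dimension $n+1$ has an $n$-chart.

*Every $n$-chart gives a coding on $L$, by formulas depending only on $n$.* Indeed, keep the copy of $\mathbb N$ in $k$. Let $y$ code two polynomials $\sum_iF_iY^i$ and $\sum_iG_iY^i$ in $k[T,X][Y]$. Put
$$\beta(y,i)=\varepsilon(F_i)/\varepsilon(G_i),$$
with value $0$ whenever this is undefined. By condition 3, every finite sequence in $L$ arises in this way.

In particular, given a chart, we can quantify over polynomials with integer coefficients and evaluate them at tuples from $L$.

**Proof of Theorem A.** A finite field is characterized by its cardinality. So let $\dim K=n+1\ge1$. Write
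$$K\cong\operatorname{Frac}(\mathbb Z[X_1,\dots,X_m]/J)$$
with $J$ a prime ideal. Since $J$ is finitely generated, the set of codes of its elements is computably enumerable, hence definable in arithmetic. Let $\theta_K$ say that there are an $n$-chart and a tuple $x=(x_1,\dots,x_m)$ such that:

- for all $G\in\mathbb Z[X_1,\dots,X_m]$, we have $G(x)=0$ if and only if $G\in J$;
- every element of the field equals $G(x)/G'(x)$ for some $G,G'\in\mathbb Z[X_1,\dots,X_m]$.

The field $K$ satisfies $\theta_K$. Conversely, suppose a finitely generated field $L$ satisfies it. By (P), the base selected by the chart is a global field. By (R), its copy of $\mathbb N$ is then the standard one. So the two conditions have their literal meaning, and they say that $L\cong K$. ∎

**Proof of Theorem B.** Keep $J$ and $x$ as above, and fix a chart of $K$. The chart interprets $\mathbb Z$ in $K$. Conversely, $K$ is interpreted in $\mathbb Z$ by codes of fractions $G/G'$ with $G'\notin J$, since equality and the field operations are expressed by membership in $J$.

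The resulting copy of $K$ inside $K$ is identified with $K$ by the definable map $(G,G')\mapsto G(x)/G'(x)$. The resulting copy of $\mathbb Z$ inside $\mathbb Z$ has arithmetically definable operations. The isomorphism from $\mathbb Z$ to this copy sends $\pm r$ to $\pm(1+\dots+1)$, with $r$ summands, and is definable by recursion. Thus the two interpretations form a bi-interpretation. ∎

**Proof of Theorem C.** We claim that the prime divisors of $K$ are exactly the valuation rings of $K$, other than $K$, of the form $A_{\mathfrak q}$, where $A$ is a finitely generated subring and $\mathfrak q$ is a prime ideal of $A$. We use two standard facts about a finitely generated domain $A$. Its normalization is finitely generated, and
$$\operatorname{ht}\mathfrak q=\dim\operatorname{Frac}(A)-\dim\operatorname{Frac}(A/\mathfrak q).$$

A proper valuation ring $A_{\mathfrak q}$ of $K$ is noetherian, hence discrete. So $\operatorname{ht}\mathfrak q=1$, and $A_{\mathfrak q}$ is a prime divisor.

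Conversely, let $\mathcal O$ be a prime divisor with maximal ideal $\mathfrak m$. Choose a normal finitely generated subring $A\subseteq\mathcal O$ that has fraction field $K$ and contains lifts of a transcendence basis of $\mathcal O/\mathfrak m$ over its prime field. Then $\mathfrak q=A\cap\mathfrak m$ has height one. So $A_{\mathfrak q}$ is a discrete valuation ring of $K$ contained in $\mathcal O\ne K$, and therefore equals $\mathcal O$. This proves the claim.

Given a $(d-1)$-chart, the subring $A$ generated by a coded finite sequence is uniformly definable. So is the ideal $\mathfrak q$ generated by a coded finite sequence in $A$. Every ideal of $A$ has this form. Consider the formula in $(x,\bar y)$ that says:

- $\bar y$ consists of a $(d-1)$-chart and codes for two such sequences;
- $\mathfrak q$ is prime, and $A_{\mathfrak q}$ is a valuation ring of $K$ other than $K$;
- $x\in A_{\mathfrak q}$.

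By the claim, the nonempty sets it defines are exactly the prime divisors. To obtain exactly the geometric ones, add the condition that every nonzero element of the image of $\mathbb Z$ in $K$ is a unit of $A_{\mathfrak q}$. ∎

## References

[AKNS] M. Aschenbrenner, A. Khélif, E. Naziazeno, T. Scanlon, *The logical complexity of finitely generated commutative rings*, Int. Math. Res. Not. (2020), 112–166.

[BDD] K. J. Becher, N. Daans, P. Dittmann, *Uniform existential definitions of valuations in function fields in one variable*, arXiv:2311.06044.

[Da] N. Daans, *Existentially defining valuations in function fields over large fields*, arXiv:2512.04896.

[DP] P. Dittmann, F. Pop, *Characterizing finitely generated fields by a single field axiom*, Ann. of Math. 198 (2023), 1203–1227.

[EKM] R. Elman, N. Karpenko, A. Merkurjev, *The Algebraic and Geometric Theory of Quadratic Forms*, AMS Colloquium Publications 56, 2008.

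[Ja] U. Jannsen, *Hasse principles for higher-dimensional fields*, Ann. of Math. 183 (2016), 1–71.

[KS] M. Kerz, S. Saito, *Cohomological Hasse principle and motivic cohomology for arithmetic schemes*, Publ. Math. IHÉS 115 (2012), 123–183.

[La] S. Lang, *On quasi algebraic closure*, Ann. of Math. 55 (1952), 373–390.

[Po] B. Poonen, *Uniform first-order definitions in finitely generated fields*, Duke Math. J. 138 (2007), 1–21.

[P1] F. Pop, *Elementary equivalence versus isomorphism*, Invent. Math. 150 (2002), 385–408.

[P2] F. Pop, *Elementary equivalence versus isomorphism, II*, Algebra Number Theory 11 (2017), 2091–2111.

[Ru] R. S. Rumely, *Undecidability and definability for the theory of global fields*, Trans. Amer. Math. Soc. 262 (1980), 195–217.

[Sc] T. Scanlon, *Infinite finitely generated fields are biinterpretable with $\mathbb N$*, J. Amer. Math. Soc. 21 (2008), 893–908; erratum, 24 (2011), 917.
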